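\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[margin=1.0in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{rmk}[mydef]{Remark}
\newtheorem{conj}[mydef]{Conjecture}
\theoremstyle{plain}
\newtheorem{cor}[mydef]{Corollary}
\newtheorem{lemma}[mydef]{Lemma}
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{prop}[mydef]{Proposition}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\FP}{\mathrm{FPdim}}

\begin{document}
\title{On the arithmetic of conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the irreducible constituents of the flat bundles of conformal blocks of any modular category, semisimple or not, are $G$-connections. They are defined over $\Qb$, and at almost all primes they have nilpotent $p$-curvature and generic radius of convergence $1$. This is the arithmetic property predicted by the conjecture of Etingof--Varchenko that such connections are of geometric origin. The proof is by reduction to positive characteristic. Its main tools are Katz's method for detecting poles by $p$-curvature and a new vanishing theorem for pluricanonical differentials on the universal curve of large genus.
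\end{abstract}

\section{Introduction}
Fix a compact connected oriented surface $\Sigma$ of genus $g$ with $k\geq 1$ boundary circles, where $2g-2+k>0$. Let $\Gamma$ be its mapping class group relative to the boundary. Let $M$ be the moduli space of smooth genus $g$ curves with $k$ marked points and a nonzero tangent vector at each of them, so that $\pi_1(M(\mathbb{C}))=\Gamma$. Representations will always be complex and finite dimensional, and connections will always be integrable. By the Riemann--Hilbert correspondence \cite{De1}, a representation $V$ of $\Gamma$ is the monodromy of a unique algebraic connection $\mathcal{V}$ on $M$ with regular singularities.

\begin{mydef}
\begin{enumerate}[label=\arabic*)]
\item A connection is \emph{globally nilpotent} if it has a model over a finitely generated ring $A\subset\mathbb{C}$ whose reduction at every closed point of $\mathrm{Spec}\,A$ has nilpotent $p$-curvature.
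\item A connection defined over $\Qb$ is \emph{globally convergent} if its pullback to any smooth curve $Y$ over a number field has generic radius $r_v=1$ at almost all finite places $v$. Here
\begin{equation}
r_v=\min\big(1,\ \liminf_n |G_n/n!|_v^{-1/n}\big),
\end{equation}
where $G_n$ is the matrix of $\nabla_{d/dx}^n$ for a nonconstant function $x$ on $Y$, and $|\cdot|_v$ is the Gauss norm.
\end{enumerate}
We call a representation $V$ of $\Gamma$ a \emph{$G$-representation} if $\mathcal{V}$ is defined over $\Qb$, globally nilpotent and globally convergent.
\end{mydef}

By theorems of Bombieri and Andr\'e \cite[Chapters IV, V]{An}, the local flat sections of a globally convergent connection along a curve, with algebraic initial values, are $G$-functions. Connections of geometric origin have all the properties in Definition 1.1, cf. \cite{Ka}, \cite{An}. The Bombieri--Dwork conjecture predicts the converse.

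A \emph{modular category} $\mathcal{C}$ is a finite ribbon category over $\mathbb{C}$ with nondegenerate braiding. We do not assume that it is semisimple. Lyubashenko \cite{Ly} attaches to $\mathcal{C}$ and a boundary label $X\in\mathcal{C}^{\boxtimes k}$ the space of \emph{conformal blocks} $Z(\Sigma;X)$, which is a projective representation of $\Gamma$. The cocycle does not depend on $X$. Hence for any two labels
\begin{equation}
Z(\Sigma;X)\otimes Z(\Sigma;X')^*
\end{equation}
is a linear representation. In genus zero, taking $X'$ to be the unit gives $Z(\Sigma;X)$ itself. For semisimple $\mathcal{C}$ these are the representations of Reshetikhin--Turaev theory.

Etingof--Varchenko \cite{EV} conjectured that the genus zero connections of a braided fusion category are of geometric origin, and Godfard \cite{Go} studies this question in every genus. Its arithmetic content, which makes sense without semisimplicity, is the following.

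\begin{conj}
For every modular category, all composition factors of (1.2) are $G$-representations.
\end{conj}

Our main result is the following.

\begin{thm}
Conjecture 1.2 holds. Moreover, the composition factors of (1.2) have algebraic characters, and only finitely many of them occur as $\mathcal{C}$ ranges over all modular categories of bounded Frobenius--Perron dimension.
\end{thm}

We deduce it from a statement in which no category appears. Embed $\Sigma$ in a closed surface of genus $G$ with connected complement. Extension by the identity gives a homomorphism $\Gamma\to\Mod_G$. Call a representation $R$ of $\Mod_G$ \emph{$\rho$-bounded} if the distinct composition factors of $R|_\Gamma$ have total dimension at most $\rho$. Their multiplicities may be arbitrarily large.

\begin{thm}
Let $\rho\geq1$, $d\geq 2g+k+4\rho+3$ and $G=\binom{d-1}{2}$. If $R$ is a $\rho$-bounded representation of $\Mod_G$, then every composition factor of $R|_\Gamma$ is a $G$-representation with algebraic character. For each $N$, only finitely many such factors arise from all $R$ with $\dim R\leq N$.
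\end{thm}

\begin{rmk}
\begin{enumerate}[label=\roman*)]
\item For categories coming from quantum groups there are constructions of conformal blocks inside the cohomology of algebraic varieties, cf. \cite{BFS}, \cite{BFM}. Where they apply, they give Conjecture 1.2. They use the Lie-theoretic description of the category.
\item The closest general result is due to Godfard \cite{Go}, who put complex Hodge structures on the conformal blocks of every \emph{semisimple} modular category. His proof rests on Ocneanu rigidity \cite{ENO}, a theorem about semisimple categories. We use no rigidity theorem, and the finiteness in Theorem 1.3 comes out of the proof. To our knowledge, global nilpotence and global convergence were not known even for general semisimple categories.
\item Esnault--Groechenig \cite{EG} proved that rigid connections on projective varieties have nilpotent $p$-curvature and Frobenius structures. Proposition 4.3 uses their idea of letting Frobenius act on a finite set of connections. The idea of controlling a field theory by passing to large genus goes back to Teleman \cite{Te}.
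\item The conformal blocks of a strongly rational vertex operator algebra form the modular functor of a semisimple modular category \cite{DW}, so Theorem 1.3 applies to them.
\item We do not construct a family of varieties. The conjecture of Etingof--Varchenko itself remains open. In Appendix C we prove the $G$-property in their setting, which reduces their conjecture, for composition factors, to that of Bombieri--Dwork.
\end{enumerate}
\end{rmk}

The use of $p$-curvature together with Katz's method follows Chen's proof of the exponential type conjecture \cite{Ch}. Chen splits the quantum connection into blocks and compares its $p$-curvature with a flat, Frobenius linear operator attached to a cohomology class. A degree count then gives nilpotence, and Katz's theorem turns nilpotence into a statement in characteristic zero. We briefly describe the two ingredients of our proof.

\textbf{The $p$-curvature at a point of the curve}. A cotangent vector to the moduli space at a curve $C$ is a quadratic differential, and it can be evaluated at any point $x\in C$. The $p$-curvature therefore gives a flat operator that depends Frobenius linearly on an element of $(T_xC)^{\otimes2}$. This operator resembles the quantum Steenrod operation in \cite{Ch}. When $C$ is nodal, it sees only the component containing $x$. The trace of its $j$-th power is the Frobenius pullback of a section of $L^{2j}$, where $L$ is the cotangent line bundle on $\Mb_{G,1}$.

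\textbf{Differentials of bounded weight}. The bundle $L$ is big, so its high powers have many sections. We show that when $G$ is large compared with $m$, every section of $L^m$ vanishes on components of small genus (Theorem 3.1). The proof is a count of weights on the space of plane curves.

The proof of Theorem 1.4 has three steps.
\begin{enumerate}[label=\arabic*)]
\item Extend the connection of $R$ to $\Mb_G$ and reduce it mod $p$. At a point of a component of type $\Sigma$, the $p$-curvature has at most $\rho$ distinct eigenvalues, and its first $\rho$ power sums vanish. Hence it is nilpotent.
\item Katz's argument, applied in a parameter, shows that globally nilpotent connections do not move in families. This gives finiteness and descent to $\Qb$.
\item Frobenius pullback preserves $\rho$-boundedness. It therefore acts on a finite set, which forces $r_v=1$.
\end{enumerate}
Theorem 1.3 follows because the gluing axiom makes the blocks in genus $G$ $\rho$-bounded with $\rho$ independent of $G$.

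\section{Logarithmic connections on the moduli of curves}
This section explains how to read off $R|_\Gamma$, and the $p$-curvature of its connection, from the boundary of $\Mb_G$. The constructions are standard.

Let $\mathcal{X}$ be a smooth Deligne--Mumford stack with a normal crossing divisor $\Delta$. In \'etale local coordinates $(t_i,y_a)$ with $\Delta=\{\prod t_i=0\}$, a logarithmic connection $E$ is given by commuting operators $\nabla_{t_i\partial_{t_i}}$ and $\nabla_{\partial_{y_a}}$. Over a perfect field of characteristic $p$, with absolute Frobenius $F$, its $p$-curvature is the $\mathcal{O}$-linear map
\begin{equation}
\psi=\sum_i(\nabla_{t_i\partial_{t_i}}^p-\nabla_{t_i\partial_{t_i}})\otimes F^*\frac{dt_i}{t_i}+\sum_a\nabla_{\partial_{y_a}}^p\otimes F^*dy_a:\ E\to E\otimes F^*\Omega^1(\log\Delta),
\end{equation}
cf. \cite[Section 5]{Ka}. Its components commute with each other. So at each geometric point it has $\mathrm{rk}\,E$ joint eigenvalues, which lie in the fibre of $F^*\Omega^1(\log\Delta)$.

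\begin{lemma}
For each $j\geq1$ there is a section $\sigma_j\in H^0(\mathcal{X},\mathrm{Sym}^j\Omega^1(\log\Delta))$ with $F^*\sigma_j=\tr(\psi^j)$.
\end{lemma}
\emph{Proof}. The components of (2.1) commute with the connection. Hence traces of their products have zero differential, and so are $p$-th powers. The $p$-th roots are unique, so the local sections they define glue.\qed

Now let $\mathcal{X}=\Mb_G$, with $\Delta$ its boundary, and assume $h:=G-g-k+1\geq1$. Fix a smooth curve $C_1$ of genus $h$ over $\Qb$ with $k$ marked points and nonzero tangent vectors. Gluing $C_1$ to a varying curve $C_0$ gives a map $\iota:M\to\Mb_G$.

Let $t_1,\dots,t_k$ be local equations of the branches of $\Delta$ that correspond to the $k$ nodes, so $\iota^*t_i=0$. The normal line to $\{t_i=0\}$ is the tensor product of the two tangent lines at the node. The chosen tangent vectors give a nonzero vector in it, on which $dt_i$ takes a value $u_i\in\mathcal{O}_M^\times$. Multiplying $t_i$ by a unit $f$ multiplies $u_i$ by $\iota^*f$. Hence
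\begin{equation}
\iota^*\Omega^1(\log\Delta)\to\Omega^1_M,\qquad \frac{dt_i}{t_i}\mapsto\frac{du_i}{u_i},\quad dy_a\mapsto d(\iota^*y_a)
\end{equation}
is well defined. Applying (2.2) to the connection form of $E$ gives a connection $\iota^\natural E$ on $M$. This is Deligne's tangential restriction \cite[Section 15]{De2}.

Let $\overline{M}$ be the fibre product of the bundles $\mathbb{P}(T_i\oplus\mathcal{O})$ over $\Mb_{g,k}$, where $T_i$ is the tangent line at the $i$-th marked point. It is a smooth proper stack containing $M$, with normal crossing boundary $\partial$. The map $\iota$ extends to $\overline{M}$. Each $u_i$ is locally a unit times a Laurent monomial in equations of $\partial$, and the other branches of $\Delta$ pull back to branches of $\partial$. So the same formula defines $\iota^\natural E$ as a logarithmic connection on $\overline{M}$.

\begin{lemma}
Let $E$ be a vector bundle of rank $N$ with a logarithmic connection on $\Mb_G$.
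\begin{enumerate}[label=\arabic*)]
\item Over $\mathbb{C}$, let $R$ be the monodromy of $E$. Then $\iota^\natural E$ has regular singularities, and its monodromy has the same character as $R|_\Gamma$.
\item In characteristic $p$, let $C=C_0\cup C_1$ be the image of a geometric point of $M$. Let $q_1,\dots,q_N\in F^*H^0(C,\omega_C^{2})$ be the eigenvalues of the $p$-curvature of $E$ at $C$. Then the eigenvalues of the $p$-curvature of $\iota^\natural E$ at that point are the restrictions $q_i|_{C_0}$.
\end{enumerate}
\end{lemma}
\emph{Proof}. 1) Regularity follows from the logarithmic extension to $\overline{M}$. Push a loop $\gamma$ in $M$ off $\Delta$ along $\epsilon$ times the normal vectors above. The new loop represents the image of $\gamma$ in $\Mod_G$. Along it we have $t_i=\epsilon u_i+O(\epsilon^2)$ and $y_a=\iota^*y_a+O(\epsilon)$, so the connection form converges to that of $\iota^\natural E$ as $\epsilon\to0$. The trace of the monodromy equals $\tr R(\gamma)$ for all $\epsilon\neq0$, hence also in the limit.

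2) Setting $t=0$ in the connection matrices gives a connection on the normal torus bundle of the stratum, and $\iota^\natural E$ is an ordinary pullback of it. Formula (2.1) is compatible with both operations. So the $p$-curvature of $\iota^\natural E$ is the image of $\psi$ under the Frobenius pullback of (2.2).

Let $Z\subset C_0$ be the set of marked points. By deformation theory, (2.2) is dual to the map $H^1(C_0,T_{C_0}(-2Z))\to H^1(C,\omega_C^{-1})$ given by extension by zero. Thus (2.2) is the restriction map $H^0(C,\omega_C^2)\to H^0(C_0,K_{C_0}^2(2Z))$.\qed

\section{Pluricanonical differentials on the universal curve}
In this section we work over an algebraically closed field $\mathbf{k}$ of characteristic different from $2$. Fix $m\geq2$ and $s\in H^0(\Mb_{G,1},L^m)$. For a stable pointed curve $(C,x)$, the value $s(C,x)$ lies in $(T_x^*C)^{\otimes m}$.

\begin{thm}
Let $d\geq2g+2m+3$ and $G=\binom{d-1}{2}$. Let $(C,x)$ be a stable pointed curve of genus $G$ with $C=C_0\cup C_1$. Suppose that $C_0$ is a smooth component of genus $g$ containing $x$, and that $C_1$ is connected of arithmetic genus at least $1$. Then $s(C,x)=0$.
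\end{thm}

We first show that $s$ does not see the nodes.

\begin{lemma}
Let $(C_0,x)$ be a smooth pointed curve of genus $g$, and let $G\geq g+m+2$. There is an element $\sigma(C_0,x)\in(T_x^*C_0)^{\otimes m}$ with the following property. Suppose $(C,x)$ is stable of genus $G$ and $C=C'\cup C_1$, where
\begin{itemize}
\item $C'$ is the component containing $x$ and has normalization $C_0$,
\item $C_1$ is connected of arithmetic genus at least $1$, and
\item either $C'$ is smooth or it meets $C_1$ in at least $m+2$ points.
\end{itemize}
Then $s(C,x)=\sigma(C_0,x)$.
\end{lemma}
\emph{Proof}. We use two observations.

(a) Fix $C'$, $x$ and the points of $C'$ where $C_1$ is attached. Then $C_1$ varies in a connected, smooth and proper moduli stack on which $L$ is trivial. So $s(C,x)$ does not depend on $C_1$.

(b) Add a further attaching point $a$ to a stable configuration and let it move over $C_0$, inserting a rational component whenever $a$ meets a special point. This gives a map $C_0\to\Mb_{G,1}$. By the usual comparison of cotangent lines under a forgetful map, $L$ pulls back to $T_x^*C_0\otimes\mathcal{O}(x)$. So $s$ is a rational function of $a$ whose only pole is at $x$, of order at most $m$. If it takes the same value at more than $m$ points, it is constant.

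Suppose first that $C'=C_0$. Write $s_n(z_1,\dots,z_n)$ for the value of $s$ when $C_1$ is attached at $z_1,\dots,z_n$, where $n\leq G-g$. By (a) it is well defined and symmetric. When $a$ meets $z_i$, the new rational component becomes part of $C_1$, which stays connected. Therefore
\begin{equation}
s_{n+1}(z_1,\dots,z_n,a)|_{a=z_i}=s_n(z_1,\dots,z_n)\qquad(1\leq i\leq n).
\end{equation}
For $m<n<G-g$, (b) gives $s_{n+1}(z_1,\dots,z_n,a)=s_n(z_1,\dots,z_n)$ for all $a$. By symmetry, $s_{n+1}$ is independent of each of its arguments. So all $s_n$ with $n>m$ equal one constant $\sigma(C_0,x)$. Descending induction using (3.1) gives the same for $n\leq m$.

In general we use induction on the number of nodes of $C'$. Let one of the attaching points $a$ move. There are at least $m+1$ other attaching points, and by (a) the value of $s$ is the same whenever $a$ meets one of them. By (b), $s$ is independent of $a$. Now move $a$ to a preimage of a node of $C'$. The new rational component joins both branches of that node to $C_1$. The resulting curve satisfies the same hypotheses, and its marked component has one node fewer.\qed

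\emph{Proof of Theorem 3.1}. Consider the affine space
\begin{equation}
\mathbb{A}=\Big\{f=\eta+\sum_{2\leq i+j\leq d}c_{ij}\xi^i\eta^j\Big\}\subset\mathbf{k}[\xi,\eta].
\end{equation}
We regard $f$ as a projective plane curve $C_f$ of degree $d$, marked at the origin $o$, which is a smooth point. Since $d\geq4$, the $2$-jet of $f$ at any point other than $o$ can be prescribed freely. A singularity that is not a node imposes four conditions on this jet. Hence $C_f$ is nodal outside a subset of $\mathbb{A}$ of codimension at least two. A nodal plane curve of degree $d$ is stable of genus $G$. So there is a \emph{polynomial} $P$ on $\mathbb{A}$ such that
\begin{equation}
s(C_f,o)=P(f)\,d\xi^{\otimes m}\quad\text{whenever $C_f$ is nodal.}
\end{equation}
Linear changes of coordinates induce isomorphisms of pointed curves. For $\epsilon\in\mathbf{k}^\times$ this gives
\begin{equation}
P\big(\epsilon^{-1}f(\epsilon\xi,\epsilon\eta)\big)=\epsilon^mP(f),\qquad P\big(\epsilon^{-1}f(\xi,\epsilon\eta)\big)=P(f).
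\end{equation}
The first identity says that $P$ is homogeneous of weight $m$ when $c_{ij}$ has weight $i+j-1\geq1$. So $P(\eta)=0$, and $P(f)$ depends only on $f$ modulo $(\xi,\eta)^{m+2}$.

Let $f_1\in\mathbb{A}$ define an irreducible nodal curve of degree $e\leq\max(m+1,2g+1)$, with normalization $\widetilde{C}_1$. Let $f_2$ be a general polynomial of degree $d-e$ with $f_2(o)=1$. Then $d-e\geq m+2\geq4$. So the curve $f_2=0$ is smooth of positive genus and meets $f_1=0$ transversally in at least $m+2$ points. It follows that $G\geq g(\widetilde{C}_1)+m+2$, and Lemma 3.2 gives
\begin{equation}
P(f_1f_2)\,d\xi^{\otimes m}=\sigma(\widetilde{C}_1,o).
\end{equation}

First take $f_1$ general of degree $m+1$. The right side of (3.5) does not depend on $f_2$. Since $P$ is a polynomial, $P(f_1f_2)=P(f_1)$ for all $f_1\in\mathbb{A}$ of degree at most $m+1$ and all $f_2$ of degree at most $d-m-1$ with $f_2(o)=1$.

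By the implicit function theorem, every $f\in\mathbb{A}$ is congruent modulo $(\xi,\eta)^{m+2}$ to $(\eta-\phi(\xi))f_2$. Here $\phi\in\xi^2\mathbf{k}[\xi]$ has degree at most $m+1$, and $f_2$ has degree at most $m$ with $f_2(o)=1$. Using the second identity in (3.4), we get
\begin{equation}
P(f)=P(\eta-\phi)=P(\eta-\epsilon^{-1}\phi)\quad\text{for all }\epsilon\in\mathbf{k}^\times.
\end{equation}
The last expression is a polynomial in $\epsilon^{-1}$ with constant term $P(\eta)=0$. Thus $P=0$.

Finally, $C_0$ has a nodal plane model of degree $2g+1$, obtained by general projection \cite[IV.3]{Ha}. For all but finitely many $x\in C_0$ we can choose coordinates in which $x=o$ and the equation $f_1$ of this model lies in $\mathbb{A}$. Then (3.5) gives $\sigma(C_0,x)=0$. By Lemma 3.2, $s(C,x)=0$ for general $x\in C_0$, and hence for all $x$ by continuity.\qed

\section{Proof of Theorem 1.3}
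We begin with Theorem 1.4, and fix $\rho$ and $G$ as in its statement. Let $R$ be a $\rho$-bounded representation of dimension $N$. Let $E$ be a vector bundle with logarithmic connection on $\Mb_G$ whose monodromy is $R$. It exists by \cite{De1} and GAGA for proper stacks. By Lemma 2.2, the composition factors of $\iota^\natural E$ on $M$ are the connections attached to the composition factors of $R|_\Gamma$.

\begin{prop}
The connection $\iota^\natural E$ is globally nilpotent.
\end{prop}
\emph{Proof}. Choose a finitely generated ring $A\subset\mathbb{C}$ in which $2\cdot N!$ is invertible and over which $E$ and $\iota$ are defined. After enlarging $A$, the connection $\iota^\natural E$ on $M_A$ has a filtration by flat subbundles whose graded pieces come from a list of total rank at most $\rho$. Reduce at a closed point of $\mathrm{Spec}\,A$. Its residue characteristic $p$ is odd and greater than $N$.

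Let $\pi:\Mb_{G,1}\to\Mb_G$ be the universal curve. Then $L=\omega_\pi$ and $\Omega^1(\log\Delta)=\pi_*L^2$. Evaluating the section $\sigma_j$ of Lemma 2.1 at the marked point gives a section $s_j\in H^0(\Mb_{G,1},L^{2j})$.

Fix a geometric point of $M$ and use the notation of Lemma 2.2. Let $x\in C_0$ be a point other than the nodes. For $1\leq j\leq\rho$, Theorem 3.1 with $m=2j$ gives
\begin{equation}
\sum_{i=1}^Nq_i(x)^j=F^*s_j(C,x)=0.
\end{equation}
By Lemma 2.2 and the filtration above, there are at most $\rho$ distinct restrictions $q_i|_{C_0}$. Let $a_1,\dots,a_l$ be the distinct nonzero values among the $q_i(x)$, with multiplicities $n_1,\dots,n_l$. Then $l\leq\rho$, and (4.1) says that $\sum_bn_ba_b^j=0$ for $j=1,\dots,l$. By the Vandermonde determinant, each $n_b$ is divisible by $p$. Since $1\leq n_b\leq N<p$, we must have $l=0$.

So $q_i|_{C_0}=0$ for every $i$. By Lemma 2.2, the $p$-curvature of $\iota^\natural E$ is nilpotent.\qed

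\begin{prop}
There is a logarithmic connection of rank $N$ on $\Mb_G$, defined over $\Qb$, whose monodromy has the same character on $\Gamma$ as $R$. For fixed $N$, only finitely many characters of $\Gamma$ arise in this way, and their values are algebraic.
\end{prop}
\emph{Proof}. By Propositions 4.1 and A.1, we can specialize $E$ to a $\Qb$-point of $\mathrm{Spec}\,A$ without changing the character of $\iota^\natural E$. This proves the first claim. There are countably many connections over $\Qb$, so the set of characters that arise is countable.

This set is also constructible in the character variety of $\Gamma$. To see this, consider the pairs $(R,W)$ of homomorphisms $\Mod_G\to GL_N(\mathbb{C})$ and $\Gamma\to GL_\rho(\mathbb{C})$ such that
\begin{equation}
\det(T-R(a))\ \text{ divides }\ \det(T-W(a))^N\quad\text{for all }a\in\mathbb{C}[\Gamma].
\end{equation}
They form a closed subvariety of the product of the two representation varieties. By the Jacobson density theorem, (4.2) holds exactly when every composition factor of $R|_\Gamma$ is a composition factor of $W$. So our set is the image of this subvariety in the character variety.

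A countable constructible set is finite. Ours is stable under $\mathrm{Aut}(\mathbb{C})$, so its members take algebraic values.\qed

It follows that the composition factors of $\iota^\natural E$ are defined over $\Qb$, and that only finitely many occur for each $N$. This finite set is again stable under $\mathrm{Aut}(\mathbb{C})$, so each factor has an algebraic character. The next proposition completes the proof of Theorem 1.4.

\begin{prop}
The composition factors of $\iota^\natural E$ are globally convergent.
\end{prop}
\emph{Proof}. By Proposition 4.2 we may assume that $E$ and $\iota$ are defined over a number field $K\subset\mathbb{C}$. After enlarging $K$, the composition factors $\mathcal{W}_1,\dots,\mathcal{W}_l$ of $\iota^\natural E$ and a composition series are defined over $K$, as is a given curve $Y\to M$. The generic radius of an extension is the minimum of the radii of its two pieces. So it suffices to treat $\iota^\natural E$.

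Let $v$ be an unramified place of odd residue characteristic $p$ at which all these data have good reduction. Extend $K\subset\mathbb{C}$ to an embedding $K_v\subset\mathbb{C}$. Let $E_j=(\Phi^*)^jE$ be the iterated Frobenius pullbacks from Appendix B. They are algebraic logarithmic connections of rank $N$ on $\Mb_G$ over $\mathcal{O}_v$.

By Proposition B.1, $\iota^\natural E_j$ has a filtration on $M_{K_v}$ whose graded pieces come from the list $(\Phi^*)^j\mathcal{W}_1,\dots,(\Phi^*)^j\mathcal{W}_l$. This list has total rank at most $\rho$. So the monodromy of every $E_j$ is $\rho$-bounded. By Proposition 4.2, there are $i<j$ such that $\iota^\natural E_i$ and $\iota^\natural E_j$ have the same character. Both have regular singularities, so they have the same composition factors over $\mathbb{C}$, and hence over $\overline{K}_v$.

Let $r_n$ be the generic radius at $v$ of the pullback of $\iota^\natural E_n$ to $Y$. We have just shown that $r_i=r_j$. On the other hand, these connections are integral at the Gauss point, so $r_n\geq|p|^{1/(p-1)}$. In this range, pullback along $x\mapsto x^p$ replaces the generic radius by its $p$-th root \cite[Section 10.4]{Ke}. (The statement there is for the line, to which one reduces by pushing forward along $x$.) Therefore $r_n=r_0^{1/p^n}$, and $r_i=r_j$ forces $r_0=1$.\qed

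We now turn to a modular category $\mathcal{C}$. Let $\mathbb{L}=\int^{U}U^\vee\otimes U$ be its canonical coend, which is self-dual. For $X\in\mathcal{C}^{\boxtimes k}$, write $X_\otimes\in\mathcal{C}$ for its image under the tensor product. We use the following properties of Lyubashenko's modular functor \cite{Ly}, cf. also \cite{BW}.
\begin{enumerate}[label=(Z\arabic*)]
\item $Z(\Sigma;X)=\Hom(1,X_\otimes\otimes\mathbb{L}^{\otimes g})$. This is a left exact functor of $X$, on which a central extension $\widetilde\Gamma$ of $\Gamma$ acts by natural automorphisms. The kernel of $\widetilde\Gamma\to\Gamma$ acts by scalars independent of $X$. The same holds for closed surfaces.
\item (Gluing) Glue $\Sigma$ to a connected surface of genus $h$ with $k$ boundary circles, obtaining a closed surface $\Sigma_G$. Then $Z(\Sigma_G)\cong Z(\Sigma;A_h)$ as projective representations of $\Gamma$, where $A_h\in\mathcal{C}^{\boxtimes k}$ represents the functor $X\mapsto\Hom(X_\otimes,\mathbb{L}^{\otimes h})$.
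\end{enumerate}
Property (Z2) is the usual gluing formula by a coend of left exact functors, rewritten using the Yoneda lemma.

\begin{lemma}
Let $h\geq\FP\,\mathcal{C}$, and let $S\in\mathcal{C}^{\boxtimes k}$ be a simple object with $Z(\Sigma;S)\neq0$. Then $S$ embeds in $A_h$.
\end{lemma}
\emph{Proof}. For every simple $U\in\mathcal{C}$, the structure map $U^\vee\otimes U\to\mathbb{L}$ is injective, because $U^\vee\boxtimes U$ embeds in the corresponding coend in $\mathcal{C}\boxtimes\mathcal{C}$. In particular $1\subset\mathbb{L}$.

Let $\mathcal{D}_n$ be the full subcategory of subquotients of direct sums of copies of $\mathbb{L}^{\otimes n}$. The $\mathcal{D}_n$ increase with $n$, and they are constant from the first repetition onward. They correspond to two-sided ideals in the basic algebra of $\mathcal{C}$, whose dimension is at most $\FP\,\mathcal{C}$. So $\mathcal{D}:=\mathcal{D}_h$ contains every $\mathcal{D}_n$, and is a finite tensor subcategory.

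Injective objects of $\mathcal{D}$ are projective \cite[Section 6.1]{EGNO}, and a projective subquotient of an object embeds in that object. Applying this to injective hulls shows that every simple object of $\mathcal{D}$ embeds in $\mathbb{L}^{\otimes h}$.

Put $B=S_\otimes$, which is a tensor product of $k$ simple objects. Then $B\otimes B^\vee\subset\mathbb{L}^{\otimes k}$. By (Z1) there is a nonzero map $B^\vee\to\mathbb{L}^{\otimes g}$, so $B^\vee$ has a simple quotient $U\in\mathcal{D}$. The object $B\otimes U$ is a quotient of $B\otimes B^\vee$, so it lies in $\mathcal{D}$. Hence so does $B\subset B\otimes U\otimes U^\vee$.

A simple quotient of $B$ therefore embeds in $\mathbb{L}^{\otimes h}$. This gives $\Hom(S,A_h)=\Hom(B,\mathbb{L}^{\otimes h})\neq0$.\qed

\emph{Proof of Theorem 1.3}. Let $W=\bigoplus_SZ(\Sigma;S)$, where $S$ runs over the simple objects of $\mathcal{C}^{\boxtimes k}$, and let $\rho=(\dim W)^2$. By left exactness, every composition factor of the $\widetilde\Gamma$-module $Z(\Sigma;X)$, for any $X$, is a composition factor of $W$. Choose $G$ as in Theorem 1.4, so large that $h\geq\FP\,\mathcal{C}$. Put
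\begin{equation}
R=Z(\Sigma_G)\otimes Z(\Sigma_G)^*.
\end{equation}
This is a linear representation of $\Mod_G$. By (Z2), every composition factor of $R|_\Gamma$ occurs in $W\otimes W^*$. So $R$ is $\rho$-bounded.

Conversely, Lemma 4.4 and left exactness show that each $Z(\Sigma;S)$ embeds in $Z(\Sigma;A_h)$. So every composition factor of $W\otimes W^*$, and hence of (1.2), occurs in $R|_\Gamma$. Theorem 1.4 now gives Conjecture 1.2 and the algebraicity of the characters.

For finiteness, let $b=\FP\,\mathcal{C}$. There are at most $b$ simple objects, each of Frobenius--Perron dimension at most $b$. Also $\FP\,\mathbb{L}\leq b^2$, since $\mathbb{L}$ is a quotient of $\bigoplus P^\vee\otimes P$, summed over the indecomposable projectives. Since $\dim\Hom(1,B)\leq\FP\,B$ for every object $B$, we can choose $\rho$, then $G$, and then $N$ in terms of $g$, $k$ and an upper bound for $b$.\qed

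\appendix
\section{Katz's argument with a parameter}
The following is the leading term argument of \cite[Theorem 13.0]{Ka}, which is also the one used in \cite[Appendix A]{Ch}. We apply it to poles in the parameter rather than in the variable of differentiation.

\begin{prop}
Let $A\subset\mathbb{C}$ be a finitely generated ring. Let $\mathcal{V}$ be a vector bundle on $M_A$ with a connection relative to $A$, whose $p$-curvature is nilpotent at every closed point of $\mathrm{Spec}\,A$. Let $S$ be an irreducible component of $\mathrm{Spec}(A\otimes\Qb)$. Then the character of the monodromy of $\mathcal{V}_b$ does not depend on $b\in S(\mathbb{C})$.
\end{prop}
\emph{Proof}. Traces of monodromy are continuous in $b$. The points of $S(\Qb)$ are dense, and any two of them lie on an irreducible curve over $\Qb$. So we may replace $S$ by a smooth curve $B$ over $\Qb$. By the Lefschetz theorem we may also replace $M$ by a smooth curve $Y$ over $\Qb$ with $\pi_1(Y)\to\pi_1(M)$ surjective. The connection on $Y\times B$ is then defined over a number field and has nilpotent $p$-curvature at almost all primes.

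Let $\overline{B}$ be the smooth compactification of $B$, and let $t$ be a local parameter at a point $b\in\overline{B}\setminus B$. Let $\mathrm{ord}$ be the valuation of $\Qb(Y\times B)$ along $Y\times\{b\}$. Put $\partial=d/dx$ for a nonconstant function $x$ on $Y$. Choose a cyclic vector $e$, with relation
\begin{equation}
\nabla_\partial^ne+a_1\nabla_\partial^{n-1}e+\dots+a_ne=0,\qquad\text{and put}\quad\nu=\max_i\frac{-\mathrm{ord}(a_i)}{i}.
\end{equation}
Suppose $\nu>0$. Adjoin a root of $t$ and use the basis $t^{i\nu}\nabla_\partial^ie$. Since $\partial t=0$, in this basis
\begin{equation}
\nabla_\partial=\partial+t^{-\nu}(A_0+\text{terms of positive order}),
\end{equation}
where $A_0$ is a companion matrix that is not nilpotent. Modulo a large prime we have $\partial^p=0$, and the $p$-curvature $\nabla_\partial^p$ has leading term $t^{-p\nu}A_0^p$. This is not nilpotent, a contradiction.

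Hence $\nu\leq0$, and $e,\dots,\nabla_\partial^{n-1}e$ span a lattice at the generic point of $Y\times\{b\}$ that is stable under $\nabla_\partial$. These lattices, for all $b$, extend $\mathcal{V}$ to a reflexive sheaf on the smooth surface $Y\times\overline{B}$. Such a sheaf is a vector bundle. Its relative connection has no pole in codimension one, and so has no pole at all. The traces of monodromy are therefore holomorphic functions on $\overline{B}$, and are constant.\qed

\section{Frobenius pullback}
Let $p$ be odd, and let $\mathcal{O}_v$ be the ring of integers of a finite unramified extension $K_v$ of $\mathbb{Q}_p$. Let $\mathcal{X}$ be $\Mb_G$ or $\overline{M}$ over $\mathcal{O}_v$, and let $E$ be a coherent sheaf on $\mathcal{X}$ with a logarithmic connection. We recall the construction of its Frobenius pullback, cf. \cite[Section 6]{Kt}.

On the $p$-adic completion of $\mathcal{X}$, each local coordinate system defines a Frobenius lift $\varphi$ by $t_i\mapsto t_i^p$ and $y_a\mapsto y_a^p$, semilinear over $\mathcal{O}_v$. For two such lifts, $\varphi'(t_i)/\varphi(t_i)\equiv1$ and $\varphi'(y_a)\equiv\varphi(y_a)$ mod $p$. Since $p^n/n!\to0$, the Taylor series
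\begin{equation}
\exp\Big(\sum_i\log\frac{\varphi'(t_i)}{\varphi(t_i)}\otimes\nabla_{t_i\partial_{t_i}}+\sum_a\big(\varphi'(y_a)-\varphi(y_a)\big)\otimes\nabla_{\partial_{y_a}}\Big)
\end{equation}
converges. It defines flat isomorphisms $\varphi'^*E\cong\varphi^*E$ that satisfy the cocycle condition. So the local pullbacks glue. By Grothendieck's existence theorem for proper stacks \cite{Ol}, the result is an algebraic coherent sheaf $\Phi^*E$. Its connection is algebraic as well, being an $\mathcal{O}$-linear splitting of the logarithmic Atiyah sequence.

\begin{prop}
\begin{enumerate}[label=\arabic*)]
\item The functor $\Phi^*$ is exact and preserves rank and local freeness.
\item For a vector bundle $E$ with logarithmic connection on $\Mb_G$, we have $\Phi^*\iota^\natural E\cong\iota^\natural\Phi^*E$ on $\overline{M}$. Likewise, $\Phi^*$ commutes with pullback to the $p$-adic completion of a smooth curve in $M$.
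\item For $\mathcal{W}$ on $\overline{M}$, the restriction of $\Phi^*\mathcal{W}$ to $M_{K_v}$ depends only on the restriction of $\mathcal{W}$. A filtration of $\mathcal{W}|_{M_{K_v}}$ by subconnections induces a filtration of $(\Phi^*\mathcal{W})|_{M_{K_v}}$ whose graded pieces are the Frobenius pullbacks of the original ones.
\end{enumerate}
\end{prop}
\emph{Proof}. 1) The lifts $\varphi$ are finite and flat.

2) Choose local lifts $\varphi$ on $\Mb_G$ and $\varphi'$ on $\overline{M}$. The two sides are the pullbacks of $E$ along $\iota\circ\varphi'$ and $\varphi\circ\iota$, which agree mod $p$. For a coordinate $t_i$ with $\iota^*t_i=0$, the form $dt_i/t_i$ is sent to $d\log\varphi'(u_i)$ on one side and to $d\log u_i^p$ on the other. Since $u_i$ is a unit times a Laurent monomial in the boundary coordinates, $\varphi'(u_i)/u_i^p\equiv1$ mod $p$. Formula (B.1), with this ratio in place of $\varphi'(t_i)/\varphi(t_i)$, gives a flat isomorphism between the two sides. It is independent of the choices by the cocycle condition, and it is algebraic by the existence theorem. The statement about curves follows directly from (B.1).

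3) Let $I$ be the ideal of the boundary $\partial$. Since $\varphi^*I=I^p$, the functor $\Phi^*$ preserves the class of sheaves killed by a power of $pI$. So we may assume our sheaves are torsion free. An isomorphism $\mathcal{W}\cong\mathcal{W}'$ on $M_{K_v}$, multiplied by a power of $p$, extends to a flat map $\mathcal{W}\to\mathcal{W}'(n\partial)$ for large $n$. Its cokernel is killed by a power of $pI$. Exactness of $\Phi^*$ gives the first claim. For the second, extend the subconnections to saturated subsheaves of $\mathcal{W}$, which are stable under the logarithmic connection, and apply 1).\qed

\section{Braided fusion categories}
We finish with the setting of \cite{EV}, in which the braiding may be degenerate and no ribbon structure is given.

\begin{cor}
Let $\mathcal{B}$ be a braided fusion category over $\mathbb{C}$, and let $U,U_1,\dots,U_n$ be simple objects, with $n\geq2$. Consider the regular connection on the configuration space of $n$ ordered points in $\mathbb{A}^1$ whose monodromy is the action of the pure braid group on $\Hom(U,U_1\otimes\dots\otimes U_n)$. Its composition factors are defined over $\Qb$, globally nilpotent and globally convergent.
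\end{cor}
\emph{Proof}. Let $\widetilde{\mathcal{B}}\to\mathcal{B}$ be the pivotal cover of \cite{ENO}. It is a spherical braided fusion category, the functor is braided, and every simple object of $\mathcal{B}$ has two lifts. Choose lifts $\widetilde{U}_i$ of the $U_i$. The given representation is then the direct sum of the representations $\Hom(\widetilde{U},\widetilde{U}_1\otimes\dots\otimes\widetilde{U}_n)$ over the two lifts $\widetilde{U}$ of $U$.

The category $\widetilde{\mathcal{B}}$ is a full braided subcategory of its Drinfeld center, which is modular \cite{EGNO}. So each summand is a genus zero space of conformal blocks with $k=n+1$. Its connection is pulled back along the map from the configuration space to $M$ that uses the standard tangent vectors at the $n$ points and at infinity. The three properties pass to pullbacks, extensions defined over $\Qb$, and subquotients. The claim therefore follows from Theorem 1.3.\qed

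\end{document}
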